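\documentclass{article}

\usepackage{amsmath,amssymb}
\usepackage{theorem}

\theoremstyle{change}
\newtheorem{theorem}{Theorem:}[section]
\newtheorem{lemma}[theorem]{Lemma:}
\newtheorem{proposition}[theorem]{Proposition:}
\newtheorem{corollary}[theorem]{Corollary:}
{\theorembodyfont{\rmfamily}\newtheorem{remark}[theorem]{Remark:}}
{\theorembodyfont{\rmfamily}\newtheorem{example}[theorem]{Example:}}
\newenvironment{proof}{{\bf Proof:}}{\qquad\hspace*{\fill}$\Box$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\EC}{\mathcal{E}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Sign}{\operatorname{Sign}}
\newcommand{\sign}{\operatorname{sign}}
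\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{The Topological Classification of Projective Transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the transformations of real projective space up to topological conjugacy, in every dimension and without any restriction on the eigenvalues. Two invertible matrices induce conjugate transformations if and only if, up to one common sign, their Jordan forms differ only in the moduli of the eigenvalues, and these moduli are ordered in the same way. This completes a classification which Kuiper obtained in 1976 under a condition on the periods. In particular, de Rham's conjecture, which is false for spheres and Euclidean spaces, is true for projective spaces. We prove this for actions of arbitrary compact groups, and we also classify complex projective transformations. Along the way we give a short proof, without surgery theory, that topologically conjugate rotations of odd order are linearly conjugate.
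\end{abstract}

\begin{center}
{\small{\bf Keywords:} Topological Conjugacy; Projective Space; Non-Linear Similarity; Jordan Form; $G$-Signature}
\end{center}

\section{Introduction}

When is a topological conjugacy between two linear maps explained by linear algebra? De Rham \cite{DR} proved that rotations of a sphere which are smoothly conjugate are linearly conjugate, and his conjecture was that a topological conjugacy suffices. Kuiper and Robbin \cite{KR} reduced the topological classification of all linear maps to the case of periodic maps. In this case Cappell and Shaneson \cite{CS} found \emph{non-linear similarities}, that is, topologically conjugate orthogonal maps which are not linearly conjugate. These exist for every order $4q\geq8$ and first occur in dimension six \cite{CSSW}. They give counterexamples on spheres as well. Hsiang and Pardon \cite{HsP} and Madsen and Rothenberg \cite{MR} showed that there are none of odd order. For a general order, Hambleton and Pedersen \cite{HP} expressed the answer through Reidemeister torsion and number theory.

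The corresponding problem on real projective space was taken up by Kuiper \cite{Ku}. Separating the eigenvalues according to their moduli, we can write two invertible linear maps as
\begin{equation}\label{eq_decomp}
 A=\lambda_1\sigma_1\oplus\cdots\oplus\lambda_k\sigma_k,\qquad
 B=\mu_1\sigma'_1\oplus\cdots\oplus\mu_l\sigma'_l,
\end{equation}
where $\lambda_1>\cdots>\lambda_k>0$, $\mu_1>\cdots>\mu_l>0$, and the spectra of all $\sigma_i$ and $\sigma'_i$ lie on the unit circle. Kuiper showed that the values of the $\lambda_i$ can be changed by a topological conjugacy. He proved that the $\sigma_i$ are invariants only under a restriction on the periods of the periodic points, since in general he was led back to de Rham's conjecture. Ayala and Kawan \cite{AK} obtained a complete classification of projective \emph{flows}, for which this obstacle does not arise, and corrected Kuiper's formulas for the dimensions of the stable manifolds. For transformations, as far as we know, the restriction has not been removed. The complex projective line is treated in \cite{RS}.

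We solve Kuiper's problem completely: \emph{the transformations of real projective space induced by $A$ and $B$ are topologically conjugate if and only if $k=l$ and there is a sign $\ep$, independent of $i$, such that each $\sigma'_i$ is linearly conjugate to $\ep\sigma_i$.} So none of the exceptional phenomena of the linear problem survives on projective space. We also show that topologically conjugate projective actions of any compact group are projectively conjugate, and we obtain the analogues of both results over $\C$.

The reason is that a homeomorphism of real projective space lifts to an \emph{odd} homeomorphism of the vector space. An odd conjugacy respects the solutions of $g^nx=-x$ as well as those of $g^nx=x$. It therefore separates the eigenvalues of a periodic map $g$ according to the power of $2$ in their orders, and on each of the resulting pieces non-linear similarity is impossible. The last fact is contained in the main theorem of Hsiang and Pardon \cite{HsP}, which could be quoted at this point. We give an independent and much shorter proof, whose main tool is the smooth $G$-signature theorem. It is an equivariant form of Gromov's proof \cite{Gro} of Novikov's theorem on rational Pontryagin classes \cite{Nov}, followed by an arithmetic argument in the style of Atiyah, Bott and Milnor \cite[Section 7]{AB}.

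After fixing notation in Section \ref{sec_prelim}, we construct the conjugacies in Section \ref{sec_constr}. Section \ref{sec_dyn} characterizes, in dynamical terms, a family of subspaces which encodes the Jordan form. These two sections follow ideas of \cite{Ku,AK}. Section \ref{sec_sign} contains the signature argument, and Section \ref{sec_rigid} derives from it the rigidity of isometries. The parts are put together in Section \ref{sec_main}.

\section{Preliminaries}\label{sec_prelim}

All vector spaces are finite-dimensional over $\K=\R$ or $\K=\C$, and \emph{similar} means linearly conjugate over $\K$. Let $\dim V\geq2$. We write $\P x\in\P(V)$ for the line spanned by $x\neq0$, and $\P W$ for the projective subspace given by a subspace $W$. Each $A\in\GL(V)$ induces the transformation $\psi_A(\P x)=\P Ax$. A \emph{topological conjugacy} from $\psi_A$ to $\psi_B$ is a homeomorphism $h$ of $\P(V)$ with $h\psi_A=\psi_Bh$. If one exists, we write $A\cong_\P B$.

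Let $V=V_1\oplus\cdots\oplus V_k$ be the splitting which belongs to $A$ in \eqref{eq_decomp}. We have the Jordan decomposition $\sigma_i=s_i\rme^{N_i}$, where $s_i$ is semisimple, $N_i$ is nilpotent, and the two commute. An inner product is \emph{adapted to $A$} if the $V_i$ are mutually orthogonal and the $s_i$ are isometries. Such inner products exist. We put
\[
 E_{i,j}:=\ker N_i\cap N_i^{j-1}V_i,\qquad j\geq1.
\]
The objects belonging to $B$ carry a prime. The multiplicity of a complex number $\zeta$ as an eigenvalue of $s_i|_{E_{i,j}}$ is the number of Jordan blocks of $\sigma_i$ with eigenvalue $\zeta$ and size at least $j$. Hence
\begin{equation}\label{eq_jordan}
 \mbox{the similarity classes of the maps $s_i|_{E_{i,j}}$, $j\geq1$, determine that of $\sigma_i$.}
\end{equation}

Let $V$ and $V'$ carry inner products. A \emph{lift} of a homeomorphism $h:\P(V)\to\P(V')$ is a norm-preserving homeomorphism $\tilde h:V\to V'$ which induces $h$ and satisfies $\tilde h(cx)=c\tilde h(x)$ for all $c\in\K$.

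\begin{lemma}\label{lem_lift}
If $\K=\R$, then $h$ has a lift. If $\K=\C$, then either $h$ or its composition with a complex conjugation of $V'$ has a lift. Which case occurs does not depend on the inner products.
\end{lemma}

\begin{proof}
A lift is the same as an isometric isomorphism between the tautological line bundles which covers $h$. Line bundles are classified by their first Stiefel--Whitney or Chern class. For the tautological bundle this class generates $H^1(\P(V);\Z/2)\cong\Z/2$ or $H^2(\P(V);\Z)\cong\Z$, respectively. Thus $h$ preserves it in the real case, and preserves it up to sign in the complex case. Complex conjugation reverses that sign.
\end{proof}

\section{Construction of Conjugacies}\label{sec_constr}

For $\K=\R$ the following theorem is due to Kuiper \cite{Ku}. We give a version of the construction which works over both fields.

\begin{theorem}\label{thm_constr}
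Let $A$ be as in \eqref{eq_decomp} and let $B=b_1\sigma_1\oplus\cdots\oplus b_k\sigma_k$, where $b_i\in\K$ and $|b_1|>\cdots>|b_k|>0$. If $\K=\R$, assume that all $b_i$ are positive. Then $A\cong_\P B$.
\end{theorem}

The theorem reduces to a statement about two summands.

\begin{lemma}\label{lem_constr}
Let $V=W\oplus Z$ with $W,Z\neq0$, let $\gamma\in\K$, and consider $A=A_W\oplus A_Z$ and $B=\rme^\gamma A_W\oplus A_Z$ in $\GL(V)$. If all eigenvalues of $A_W$ and of $\rme^\gamma A_W$ are larger in modulus than all eigenvalues of $A_Z$, then $A\cong_\P B$.
\end{lemma}

\begin{proof}[of Theorem \ref{thm_constr}]
For $j=1,\ldots,k-1$ in turn, multiply the first $j$ summands of $A$ by $(b_j/b_{j+1})(\lambda_{j+1}/\lambda_j)$. This changes the quotient of the $j$-th and the $(j+1)$-st coefficient to $b_j/b_{j+1}$ and leaves the other consecutive quotients unchanged. All these quotients keep a modulus greater than one, so Lemma \ref{lem_constr} applies to each step. The final map is a scalar multiple of $B$.
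\end{proof}

\begin{proof}[of Lemma \ref{lem_constr}]
Let $\P(V)^*$ be the complement of $\P W\cup\P Z$. For $p=\P(w+z)\in\P(V)^*$ put $\beta(p)=\ln(\|w\|/\|z\|)$. By the assumption on the eigenvalues, the norms on $W$ and $Z$ can be chosen so that, for some $\delta>0$,
\[
 \delta\leq\beta(\psi_Cp)-\beta(p)\leq\delta^{-1}\qquad\mbox{for all } p\in\P(V)^*,\ C\in\{A,B\}.
\]
Let $t\mapsto\beta_C(p,t)$ be the piecewise linear interpolation of $n\mapsto\beta(\psi_C^np)$, $n\in\Z$. Its slopes lie in $[\delta,\delta^{-1}]$. So it has a unique zero $t_C(p)$, which depends continuously on $p$ and satisfies $t_C(\psi_Cp)=t_C(p)-1$. Define
\[
 h(p):=\P\big(\rme^{-\gamma t_A(p)}w+z\big).
\]
Then $h\psi_A=\psi_Bh$ on $\P(V)^*$. Moreover,
\[
 \beta_B(h(p),t)=\beta_A(p,t)+(t-t_A(p))\operatorname{Re}\gamma,
\]
first for integers $t$ and then for all $t$. Hence $t_B(h(p))=t_A(p)$. By symmetry, $p\mapsto\P(\rme^{\gamma t_B(p)}w+z)$ is a two-sided inverse of $h$.

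Extend $h$ by the identity on $\P W\cup\P Z$, where $\psi_A=\psi_B$. The bounds on the slopes and the equality $t_B(h(p))=t_A(p)$ show that $\beta(h(p))\to\pm\infty$ when $\beta(p)\to\pm\infty$. Since $h$ changes neither $\P w$ nor $\P z$, the extension is continuous. As a continuous bijection of a compact Hausdorff space, it is a homeomorphism.
\end{proof}

\section{Dynamical Invariants of Projective Transformations}\label{sec_dyn}

In this section $A$ and $B$ are as in \eqref{eq_decomp}, and $h$ is a topological conjugacy from $\psi_A$ to $\psi_B$. We show that $h$ respects all subspaces $E_{i,j}$. Let $d$ be the angular metric on $\P(V)$ for an inner product adapted to $A$.

\subsection{The Recurrent Set and the Morse Sets}

A point is \emph{recurrent} if it lies in its own $\omega$-limit set. See \cite{Ku,AK,FPS} for the descriptions in this subsection.

\begin{lemma}\label{lem_asymp}
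Let $x=x_1+\cdots+x_k\neq0$ with $x_i\in V_i$. Let $i$ be the smallest index with $x_i\neq0$, and let $m\geq0$ be maximal with $v:=N_i^mx_i\neq0$. Then $v\in E_{i,1}$ and $d(\psi_A^n\P x,\psi_A^n\P v)\to0$ as $n\to\infty$. The same holds for $n\to-\infty$ if $i$ is the largest index with $x_i\neq0$.
\end{lemma}

\begin{proof}
We have $A^nx=\sum_r\lambda_r^ns_r^n\rme^{nN_r}x_r=\lambda_i^n\frac{n^m}{m!}\,(s_i^nv+o(1))$, and $A^nv=\lambda_i^ns_i^nv$.
\end{proof}

\begin{proposition}\label{prop_morse}
We have $k=l$, $h(\P V_i)=\P V_i'$ and $h(\P E_{i,1})=\P E'_{i,1}$ for all $i$.
\end{proposition}

\begin{proof}
On $\P E_{i,1}$ the map $\psi_A$ is an isometry, so all points of this set are recurrent. By Lemma \ref{lem_asymp} there are no other recurrent points. Hence the $\P E_{i,1}$ are the connected components of the recurrent set, and $k=l$. By the same lemma, there is an orbit with $\omega$-limit set in $\P E_{i,1}$ and $\alpha$-limit set in $\P E_{r,1}$ if and only if $i\leq r$. So $h$ preserves the numbering of the components. Finally, $\P V_i$ consists of the points whose two limit sets both lie in $\P E_{i,1}$.
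\end{proof}

\subsection{Stable Manifolds}

For $p\in\P E_{i,1}$ let
\[
 \st(p):=\{q\in\P V_i\ :\ d(\psi_A^np,\psi_A^nq)\to0\mbox{ as }n\to\infty\},
\]
and let $D(p)$ be the topological dimension of this set. By Proposition \ref{prop_morse} and uniform continuity, $h$ maps $\st(p)$ onto the corresponding set of $h(p)$. Hence $D'(h(p))=D(p)$. Put $\kappa_{i,j}:=\dim_\R\ker N_i^j$ for $j\geq0$.

\begin{lemma}\label{lem_dim}
If $v\in E_{i,j}\setminus E_{i,j+1}$, then $D(\P v)=\kappa_{i,j-1}$.
\end{lemma}

\begin{proof}
Distinct points of $\P E_{i,1}$ are not asymptotic, because $\psi_A$ is an isometry there. So Lemma \ref{lem_asymp} gives
\[
 \st(\P v)=\bigcup_{m\geq0}\{\P x\ :\ x\in V_i,\ N_i^mx=v\}.
\]
The $m$-th set is nonempty exactly if $m\leq j-1$. In this case it is homeomorphic to the affine space $\{x:N_i^mx=v\}$ of dimension $\kappa_{i,m}$. These sets are $\sigma$-compact, so the claim follows from the countable sum theorem of dimension theory.
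\end{proof}

\begin{proposition}\label{prop_filtration}
We have $h(\P E_{i,j})=\P E'_{i,j}$ for all $i$ and $j$.
\end{proposition}

\begin{proof}
We prove this together with $\kappa_{i,j-1}=\kappa'_{i,j-1}$ by induction on $j$. The case $j=1$ is Proposition \ref{prop_morse}. Assume both claims for $j$. Then $\dim E_{i,j}=\dim E'_{i,j}$ by invariance of dimension. Since $N_i^{j-1}$ maps $\ker N_i^j$ onto $E_{i,j}$,
\[
 \kappa_{i,j}=\kappa_{i,j-1}+\dim_\R E_{i,j}=\kappa'_{i,j}.
\]
This formula and Lemma \ref{lem_dim} also show that
\[
 \P E_{i,j+1}=\{p\in\P E_{i,j}\ :\ D(p)>\kappa_{i,j-1}\},
\]
and likewise for $B$. Therefore $h(\P E_{i,j+1})=\P E'_{i,j+1}$.
\end{proof}

\section{A Signature Invariant of Periodic Maps}\label{sec_sign}

For an orthogonal map $g$ of a Euclidean space we define
\[
 \nu(g):=\prod_{\zeta\neq1}\frac{|1+\zeta|}{|1-\zeta|},
\]
where $\zeta$ runs through the complex eigenvalues of $g$, counted with multiplicity. For an isolated fixed point, this is the squared modulus of its contribution to the Atiyah--Bott signature formula \cite{AB}. The goal of this section is the following theorem.

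\begin{theorem}\label{thm_nu}
Let $g$ and $g'$ be orthogonal maps of finite order of Euclidean spaces $V$ and $V'$. If there is a homeomorphism $h:V\to V'$ with $hg=g'h$, then $\nu(g)=\nu(g')$.
\end{theorem}

The invariance of such numbers is known from the topological $G$-signature theorem of Cappell, Shaneson and Weinberger \cite{CSW}. Our proof uses smooth manifolds only.

\subsection{Twisted Signatures}

Let $G$ be a finite cyclic group with generator $g$. We write $Y^g$ for the fixed point set in a $G$-space $Y$. Suppose that $G$ acts on a complex vector space $U$ and preserves a Hermitian form, which may be degenerate. The eigenspaces $U_\zeta$ of $g$ are then mutually orthogonal, and we put $\Sign(g,U):=\sum_\zeta\zeta\,\sign(U_\zeta)$.

A \emph{coefficient system} on a $G$-manifold $Y$ is a flat complex $G$-vector bundle $\EC$ with an invariant, parallel, nondegenerate Hermitian form, which may be indefinite. This notion does not depend on a smooth structure. There is an invariant orthogonal splitting $\EC=\EC^+\oplus\EC^-$ into a positive and a negative subbundle, which need not be flat, and it is unique up to homotopy. Over $Y^g$ these bundles split into eigenbundles of $g$, and we put
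\[
 \ch_g\EC:=\sum_\zeta\zeta\,\big(\ch\EC^+_\zeta-\ch\EC^-_\zeta\big)\in H^*(Y^g;\C).
\]
This class is multiplicative under tensor products.

Let $M$ be a closed oriented smooth $2n$-manifold on which $G$ acts smoothly, preserving the orientation. The cup product and the form on $\EC$ give the nondegenerate Hermitian form $\rmi^n\langle x\cup y,[M]\rangle$ on $H^n(M;\EC)$. Let $\Sign(g,M;\EC):=\Sign(g,H^n(M;\EC))$. We need the following case of the $G$-signature theorem.

\begin{proposition}\label{prop_gsign}
Assume that $M^g$ is stably parallelizable of dimension $2q$ and that its normal bundle is equivariantly isomorphic to $M^g\times U$, where $U$ is an oriented orthogonal representation on which $g$ has no eigenvalue $\pm1$. Orient $M^g$ by the orientations of $M$ and $U$. Then
\[
 |\Sign(g,M;\EC)|=2^q\,\nu(g|_U)^{1/2}\,\big|\langle\ch_g\EC,[M^g]\rangle\big|.
\]
\end{proposition}

\begin{proof}
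By Lusztig \cite{Lus} and Meyer \cite{Mey}, the twisted signature is the index of an elliptic operator whose symbol class is that of the signature operator multiplied by $\EC^+-\EC^-$. The operator depends only on a Riemannian metric and on the splitting of $\EC$. If both are invariant, its $G$-index at $g$ is $\Sign(g,M;\EC)$. The Lefschetz formula of Atiyah and Singer \cite[Theorems 3.9 and 6.12]{AS} expresses this number as
\[
 \pm2^q\prod_j\big(\rmi\tan(\theta_j/2)\big)^{-1}\,\langle\ch_g\EC\cup\mathcal{L},[M^g]\rangle.
\]
Here the $\theta_j$ are the rotation angles of $g$ on $U$, and $\mathcal{L}=1+\cdots$ is a polynomial in the Pontryagin classes of $M^g$ and the Chern classes of the eigenbundles of its normal bundle. Our assumptions give $\mathcal{L}=1$.
\end{proof}

The next lemma is Novikov's observation on hypersurfaces \cite{Nov}, with coefficients and a group action.

\begin{lemma}\label{lem_novikov}
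Let $G$ act smoothly on an oriented $(2n+1)$-manifold $\Omega$, preserving the orientation, and let $\EC$ be a coefficient system with $\dim H^n(\Omega;\EC)<\infty$. Let $M$ be a regular level set of a proper invariant smooth function $\Omega\to\R$. Then
\[
 \Sign(g,M;\EC)=\Sign(g,H^n(\Omega;\EC)),
\]
where the form on the right is $\rmi^n\langle x\cup y,[M]\rangle$. In particular, the left side depends only on the class $[M]\in H_{2n}(\Omega)$.
\end{lemma}

\begin{proof}
We omit $\EC$ from the notation. The hypersurface $M$ divides $\Omega$ into two closed halves $\Omega_\pm$. Let $I_\pm$ and $J_\pm$ be the images of $H^n(\Omega_\pm)$ and $H^n_c(\Omega_\pm)$ in $H^n(M)$. By Poincar\'e--Lefschetz duality, $I_\pm^\perp$ is the kernel of $H^n(M)\to H^{n+1}_c(\Omega_\pm,M)$, which is $J_\pm$. As $J_\pm\subset I_\pm$, the spaces $J_\pm$ are isotropic. By Mayer--Vietoris, the image of $H^n(\Omega)$ is $I:=I_+\cap I_-$. Thus $I^\perp=J_++J_-$.

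All these subspaces are invariant, so we may argue in each eigenspace of $g$ separately. A Hermitian space spanned by two isotropic subspaces has signature zero, because modulo the radical one of them has at least half the dimension. Hence $\Sign(g,I^\perp)=0$. For any subspace $I$ of a nondegenerate Hermitian space, the signatures of $I$ and $I^\perp$ add up to that of the whole space. (Pass to $K^\perp/K=I/K\oplus I^\perp/K$, where $K=I\cap I^\perp$.) So $\Sign(g,M;\EC)=\Sign(g,I)$. Finally, the surjection $H^n(\Omega)\to I$ preserves the forms, and hence the signatures.
\end{proof}

\subsection{Test Surfaces and the Proof of Invariance}

\begin{lemma}\label{lem_surface}
Let $g$ act on a Euclidean plane $L$ by a rotation of order $d\neq2$, and trivially on $\R$. Then there are an invariant handlebody in $L\times\R$, with smooth boundary $\Sigma$, and a coefficient system $\EC$ on $\Sigma$ such that $\langle\ch_g\EC,[\Sigma^g]\rangle\neq0$. Here $\Sigma^g$ is oriented as a hypersurface of $L^g\times\R$ by the outward normal.
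\end{lemma}

\begin{proof}
If $d=1$, take $\Sigma$ of genus two. The holonomy of a hyperbolic metric on $\Sigma$ lifts to $\mathrm{SL}_2(\R)\cong\mathrm{SU}(1,1)$. For the associated flat bundle $\EC$, with trivial $G$-action, $\EC^+$ and $\EC^-$ are square roots of the tangent and the cotangent bundle, in some order. The number in question is therefore $\pm2$.

Now let $d\geq3$. Join the poles $(0,\pm1)$ of the unit sphere in $L\times\R$ by $d$ meridians which are permuted cyclically by $g$. Let $\Sigma$ be the boundary of a thin invariant regular neighborhood of this graph. The neighborhood meets the axis $0\times\R$ in two intervals. So $\Sigma^g$ consists of four points $P_1,\ldots,P_4$, which carry the signs $-,+,-,+$ when ordered by height.

On $\Sigma\setminus\Sigma^g$ the group $G$ acts through a free action of $\Z/d$, and the quotient is a connected oriented surface with four punctures. Let $\omega=\rme^{2\pi\rmi/d}$. The quotient carries a flat unitary line bundle with holonomies $1,\omega,1,\omega^{-1}$ around the punctures, since the product of these numbers is one. Its pullback has trivial holonomy around each $P_r$, and so it extends to a coefficient system $\EC=\EC^+$ on $\Sigma$. The map $g$ acts trivially on the fiber at $P_r$ if and only if the holonomy around the corresponding puncture is trivial. Hence it acts by $1,\zeta,1,\zeta'$, with roots of unity $\zeta,\zeta'\neq1$, and
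\[
 \langle\ch_g\EC,[\Sigma^g]\rangle=\zeta+\zeta'-2\neq0.
\]
\end{proof}

\begin{proof}[of Theorem \ref{thm_nu}]
We divide the proof into three steps.

\emph{Step 1.} We make some reductions. The map $h$ takes $\ker(g^j-\id)$ onto $\ker(g'^j-\id)$ for every $j$. By invariance of dimension, $1$ has the same multiplicity for $g$ and $g'$, and so has $-1$. If $-1$ is an eigenvalue, then $\nu(g)=\nu(g')=0$. Assume that it is not. Adding a trivial line to $V$ and $V'$ if necessary, we may suppose that the fixed subspaces have even dimension $2q$. Then $V=L_1\oplus\cdots\oplus L_n$, where $g$ acts on each plane $L_j$ by a rotation of order different from two. We let $G=\langle g\rangle$ act on $V'$ through $g'$.

\emph{Step 2.} We embed a product of surfaces as a hypersurface. Let $(\Sigma_j,\EC_j)$ be given by Lemma \ref{lem_surface} for $L_j$, and put $X:=\Sigma_1\times\cdots\times\Sigma_n$. An invariant tubular neighborhood, with the parameter increasing outward, is an equivariant open embedding $e_j:\Sigma_j\times\R\to L_j\times\R$. Apply $e_n,e_{n-1},\ldots,e_1$ in turn, each time to the factor $\Sigma_j$ and the last coordinate. This gives an equivariant open embedding
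\begin{align*}
 X\times\R&\to\Sigma_1\times\cdots\times\Sigma_{n-1}\times L_n\times\R\\
 &\to\Sigma_1\times\cdots\times\Sigma_{n-2}\times L_{n-1}\times L_n\times\R\to\cdots\to V\times\R.
\end{align*}
Let $\Omega$ be its image, and let $f:\Omega\to\R$ correspond to the projection $X\times\R\to\R$. We identify $X$ with $f^{-1}(0)$. Let $\EC$ be the tensor product of the pullbacks of the $\EC_j$ to $\Omega$.

On fixed point sets, each $e_j$ preserves the orientation. So the orientation of $X^g$ as a level set of $f$ in $V^g\times\R$ is the product orientation, and
\[
 c:=\langle\ch_g\EC,[X^g]\rangle=\prod_{j=1}^n\langle\ch_g\EC_j,[\Sigma_j^g]\rangle\neq0.
\]

\emph{Step 3.} We compute one signature in two ways. Let $\Phi:=h\times\id$ and $\Omega':=\Phi(\Omega)$. This is an invariant open subset of $V'\times\R$, to which we transport $\EC$. By approximation and averaging, there is an invariant smooth function $f':\Omega'\to\R$ with $|f'-f\circ\Phi^{-1}|<1$. It is proper and properly homotopic to $f\circ\Phi^{-1}$. Let $M$ be a regular level set of $f'$.

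At a fixed point, the gradient of $f'$ is tangent to $V'^g\times\R$. Hence $M^g$ is a regular level set of $f'$ on the open subset $\Omega'^g$ of $V'^g\times\R$. In particular, $M^g$ is stably parallelizable, and its normal bundle in $M$ is $M^g\times(V'^g)^\perp$. The analogous statements hold for $X$.

The classes $[M]$ and $[M^g]$ are Poincar\'e dual, in $\Omega'$ and $\Omega'^g$, to the pullback under $f'$ of the generator of $H^1_c(\R)$. The same holds for $[X]$, $[X^g]$ and $f$. The map $\Phi$ preserves or reverses the orientation globally on the connected space $V\times\R$, and likewise on $V^g\times\R$. Therefore
\[
 [M]=\pm\Phi_*[X]\in H_{2n}(\Omega'),\qquad [M^g]=\pm\Phi_*[X^g]\in H_{2q}(\Omega'^g).
\]
By the first equality and Lemma \ref{lem_novikov}, $\Sign(g,M;\EC)=\pm\Sign(g,X;\EC)$. By the second, $\langle\ch_g\EC,[M^g]\rangle=\pm c$. Applying Proposition \ref{prop_gsign} to $M$ and to $X$, we obtain
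\[
 2^q\,\nu(g')^{1/2}\,|c|=2^q\,\nu(g)^{1/2}\,|c|.
\]
Since $c\neq0$, the theorem follows.
\end{proof}

\section{Rigidity of Isometries}\label{sec_rigid}

\subsection{Odd Homeomorphisms}

The invariant $\nu$ gives no information in the presence of the eigenvalue $-1$. Under the hypothesis of the next proposition, this eigenvalue does not occur for the powers of $g$ that we need. The statement is a case of the theorem of Hsiang and Pardon \cite{HsP}, and it includes all maps of odd order.

\begin{proposition}\label{prop_pure}
Let $g$ and $g'$ be topologically conjugate orthogonal maps of finite order. Assume that the orders of all eigenvalues of $g$ contain exactly the same power of $2$. Then $g$ and $g'$ are similar.
\end{proposition}

\begin{proof}
We use induction on the common order $m$ of $g$ and $g'$. For a root of unity $\zeta$, let $e(\zeta)$ be its multiplicity for $g$ minus its multiplicity for $g'$. If $d$ is a proper divisor of $m$, the induction hypothesis applies to the restrictions of $g$ and $g'$ to the fixed subspaces of their $d$-th powers. So $e$ is supported on the primitive $m$-th roots of unity. Write $e_a:=e(\rme^{2\pi\rmi a/m})$ for $a\in(\Z/m)^\times$. We must show that
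\begin{equation}\label{eq_fourier}
 \sum_ae_a\chi(a)=0
\end{equation}
for every character $\chi$ of $(\Z/m)^\times$. For odd $\chi$ this follows from $e_{-a}=e_a$. For trivial $\chi$ it follows from the equality of the dimensions.

Let $\chi$ be even and nontrivial. We regard it as a primitive Dirichlet character modulo its conductor $f$. Then $f$ divides $m$, $f>2$, and $f\not\equiv2\pmod4$, as for every conductor. Let $b\in(\Z/f)^\times$. The order of each eigenvalue of $g$ contains the same power of $2$ as $m$. Hence the order of each eigenvalue of $g^{bm/f}$ contains the same power of $2$ as $f$, and so it is not equal to $2$. By Theorem \ref{thm_nu},
\[
 \nu(g^{bm/f})=\nu(g'^{\,bm/f})\neq0.
\]
Take logarithms. The eigenvalues of $g$ and $g'$ of order less than $m$ cancel, and we are left with
\[
 \sum_ae_a\,\ell(ab/f)=0,\qquad\mbox{where }\ \ell(t):=\ln\frac{|1+\rme^{2\pi\rmi t}|}{|1-\rme^{2\pi\rmi t}|}.
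\]
Multiplying by $\bar\chi(b)$ and summing over $b$, we get
\[
 \Big(\sum_ae_a\chi(a)\Big)\cdot S=0,\qquad\mbox{where }\ S:=\sum_b\bar\chi(b)\,\ell(b/f).
\]
For $2t\notin\Z$ we have $\ell(t)=2\sum r^{-1}\cos(2\pi rt)$, the sum running over the odd $r\geq1$. Since $\chi$ is even and primitive, $\sum_b\bar\chi(b)\cos(2\pi rb/f)=\chi(r)\tau(\bar\chi)$ for all $r$, where the Gauss sum $\tau(\bar\chi)$ is nonzero. Thus
\[
 S=2\tau(\bar\chi)\sum_{r\ \mathrm{odd}}\frac{\chi(r)}{r}=(2-\chi(2))\,\tau(\bar\chi)\,L(1,\chi).
\]
This is nonzero by Dirichlet's theorem $L(1,\chi)\neq0$, and \eqref{eq_fourier} follows.
\end{proof}

For odd conjugacies no hypothesis on the eigenvalues is needed.

\begin{theorem}\label{thm_odd}
Let $F:V\to V'$ be a homeomorphism of Euclidean spaces with $F(-x)=-F(x)$. Then there is a linear isomorphism $T:V\to V'$ such that $Tg=g'T$ for all orthogonal maps $g,g'$ with $Fg=g'F$.
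\end{theorem}

\begin{proof}
The pairs $(g,g')$ with $Fg=g'F$ form a closed subgroup $G$ of $\mathrm{O}(V)\times\mathrm{O}(V')$. We have to show that its representations on $V$ and $V'$ are isomorphic, that is, that their characters agree. The elements of finite order are dense in a compact Lie group. So it suffices to show that $g$ and $g'$ are similar if $(g,g')\in G$ has order $2^ab$ with $b$ odd. Put
\[
 U_0:=\{x:g^bx=x\},\qquad U_j:=\{x:g^{2^{j-1}b}x=-x\},\quad 1\leq j\leq a,
\]
and define $U_j'$ in the same way for $g'$. Then $V=U_0\oplus\cdots\oplus U_a$, and the order of every eigenvalue of $g|_{U_j}$ is an odd multiple of $2^j$. Because $F$ is odd, $F(U_j)=U_j'$. By Proposition \ref{prop_pure}, the maps $g|_{U_j}$ and $g'|_{U_j'}$ are similar for every $j$.
\end{proof}

\subsection{Complex Lifts}

Over $\C$ a lift commutes with all scalars, and an elementary argument suffices.

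\begin{lemma}\label{lem_complex}
Let $V,V'\neq0$ be Hermitian spaces, and let $h:\P(V)\to\P(V')$ be a homeomorphism with a lift $\tilde h$. Let $G$ be the compact group of pairs $\gamma=(g,g')$ of unitary maps with $h\psi_g=\psi_{g'}h$. Then there is a continuous homomorphism $\chi:G\to S^1$ such that
\[
 \tilde h\big(\ker(g-\zeta\id)\big)=\ker(g'-\chi(\gamma)\zeta\id)\qquad\mbox{for all }\gamma\in G,\ \zeta\in\C.
\]
\end{lemma}

\begin{proof}
The equation $g'\tilde h(x)=c(\gamma,\P x)\,\tilde h(gx)$ defines a continuous function $c:G\times\P(V)\to S^1$ with
\[
 c(\gamma_1\gamma_2,p)=c(\gamma_1,\psi_{g_2}p)\,c(\gamma_2,p).
\]
Since $\P(V)$ is simply connected, we can write $c(\gamma,p)=\chi(\gamma)\rme^{\rmi u(\gamma,p)}$ in a unique way, with $u(\gamma,\cdot)$ real, continuous, and of mean zero for the unitarily invariant measure. Both $\chi$ and $u$ are continuous. By uniqueness, $\chi$ is a homomorphism and $u(\gamma_1\gamma_2,p)=u(\gamma_1,\psi_{g_2}p)+u(\gamma_2,p)$.

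If $\psi_gp=p$, then $u(\gamma^n,p)=nu(\gamma,p)$ for all $n$. As $u$ is bounded, $u(\gamma,p)=0$. So $gx=\zeta x$ implies $g'\tilde h(x)=\chi(\gamma)\zeta\tilde h(x)$. This proves one inclusion. The other follows because $h$ maps the fixed points of $\psi_g$ onto those of $\psi_{g'}$.
\end{proof}

\subsection{De Rham's Conjecture for Projective Spaces}

\begin{theorem}\label{thm_compact}
Let $\rho,\rho':K\to\mathrm{PGL}(V)$ be continuous homomorphisms of a compact group. If the two actions on $\P(V)$ are conjugate by a homeomorphism, then they are conjugate by a map which is induced by a linear automorphism of $V$ or, for $\K=\C$, by a linear or antilinear one.
\end{theorem}

\begin{proof}
Let $h$ be the conjugacy. If $\K=\C$, we may replace $\rho'$ by its complex conjugate and so assume that $h$ can be lifted (Lemma \ref{lem_lift}). Choose two inner products on $V$ for which the elements of $\rho(K)$ and of $\rho'(K)$, respectively, are represented by isometries. Let $\tilde h$ be a lift with respect to them, and let the isometries $g$ and $g'$ represent $\rho(\xi)$ and $\rho'(\xi)$, where $\xi\in K$.

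If $\K=\R$, then $g'\tilde h(x)=\pm\tilde h(gx)$, and the sign is constant because $\P(V)$ is connected. Changing the sign of $g'$ if necessary, we have $\tilde hg=g'\tilde h$. The map $T$ of Theorem \ref{thm_odd}, which does not depend on $\xi$, then conjugates $\rho$ to $\rho'$.

If $\K=\C$, Lemma \ref{lem_complex} and invariance of dimension show that the representations $\gamma\mapsto\chi(\gamma)g$ and $\gamma\mapsto g'$ of $G$ have the same character. An isomorphism between them conjugates $\rho$ to $\rho'$.
\end{proof}

\section{The Main Theorem}\label{sec_main}

We now have all ingredients of the classification.

\begin{theorem}\label{thm_main}
Let $A,B\in\GL(V)$ be written as in \eqref{eq_decomp}.
\begin{enumerate}
\item[(a)] Let $\K=\R$. Then $\psi_A$ and $\psi_B$ are topologically conjugate if and only if $k=l$ and there is $\ep\in\{1,-1\}$ such that $\sigma_i'$ is similar to $\ep\sigma_i$ for all $i$.
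\item[(b)] Let $\K=\C$. Then $\psi_A$ and $\psi_B$ are topologically conjugate if and only if $k=l$ and there are $c_1,\ldots,c_k\in S^1$ such that either $\sigma_i'$ is similar to $c_i\sigma_i$ for all $i$, or $\sigma_i'$ is similar to $c_i\overline{\sigma_i}$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
The conditions are sufficient by Theorem \ref{thm_constr}, because $\psi_{-A}=\psi_A$ and because complex conjugation conjugates $\psi_A$ to $\psi_{\overline A}$.

Conversely, let $h$ be a topological conjugacy from $\psi_A$ to $\psi_B$. In the complex case we may replace $B$ by $\overline B$. So by Lemma \ref{lem_lift} we may assume that $h$ has a lift $\tilde h$, with respect to inner products adapted to $A$ in the domain and to $B$ in the range. Propositions \ref{prop_morse} and \ref{prop_filtration} give $k=l$ and
\[
 \tilde h(E_{i,j})=E'_{i,j}\qquad\mbox{for all } i,j.
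\]
On these spaces $A$ and $B$ act as $\lambda_is_i$ and $\mu_is_i'$, respectively.

(a) We have $B\tilde h(x)=c(\P x)\,\tilde h(Ax)$ with a continuous function $c:\P(V)\to\R\setminus\{0\}$. Since $\P(V)$ is connected, $c$ has a constant sign $\ep$. For $x\in E_{i,j}$, a comparison of the norms yields
\[
 s_i'\tilde h(x)=\ep\,\tilde h(s_ix)=\tilde h(\ep s_ix).
\]
Thus $\tilde h|_{E_{i,j}}$ is an odd homeomorphism which conjugates the orthogonal maps $\ep s_i|_{E_{i,j}}$ and $s_i'|_{E'_{i,j}}$. By Theorem \ref{thm_odd} these maps are similar. Now \eqref{eq_jordan} shows that $\ep\sigma_i$ and $\sigma_i'$ are similar.

(b) Apply Lemma \ref{lem_complex} to the restriction $\P E_{i,1}\to\P E'_{i,1}$ of $h$ and to the pair of unitary maps given by $s_i$ and $s_i'$. We obtain $c_i\in S^1$ such that $\tilde h$ maps the $\zeta$-eigenspace of $s_i$ in $E_{i,1}$ onto the $c_i\zeta$-eigenspace of $s_i'$ in $E'_{i,1}$, for every $\zeta$. Intersect these eigenspaces with $E_{i,j}$ and $E'_{i,j}$ and compare dimensions. It follows that $c_is_i|_{E_{i,j}}$ and $s_i'|_{E'_{i,j}}$ are similar for every $j$. Again \eqref{eq_jordan} completes the proof.
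\end{proof}

\begin{example}
The necessity in (a) fails for the maps induced on the sphere. Let $g,g'\in\mathrm{O}(n)$ be topologically conjugate but not similar \cite{CS}. Put $A=g\oplus\id_r$ and $B=g'\oplus\id_r$ with $r>n$. The unit sphere of $\R^{n+r}$ is equivariantly the one-point compactification of $\R^n\times\R^{r-1}$, so $A$ and $B$ are topologically conjugate on it. However, $B$ is not similar to $A$, and it is not similar to $-A$, since both $A$ and $B$ have positive trace. Hence $\psi_A$ and $\psi_B$ are not topologically conjugate.
\end{example}

\begin{remark}
Theorem \ref{thm_main} contains the necessity part of the classification of real projective flows in \cite{AK}. Apply (a) to the time-$t$ maps, with $t>0$ so small that all eigenvalues have positive real part. Then $\ep=1$, and taking principal logarithms gives the corresponding statement for the generators.
\end{remark}

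\begin{thebibliography}{99}

\bibitem{AB} M.~F.~Atiyah, R.~Bott, A Lefschetz fixed point formula for elliptic complexes. II. Applications. Ann. of Math. 88 (1968), 451--491.

\bibitem{AS} M.~F.~Atiyah, I.~M.~Singer, The index of elliptic operators. III. Ann. of Math. 87 (1968), 546--604.

\bibitem{AK} V.~Ayala, C.~Kawan, Topological conjugacy of real projective flows. arXiv:1311.0401.

\bibitem{CS} S.~E.~Cappell, J.~L.~Shaneson, Non-linear similarity. Ann. of Math. 113 (1981), 315--355.

\bibitem{CSSW} S.~E.~Cappell, J.~L.~Shaneson, M.~Steinberger, J.~E.~West, Nonlinear similarity begins in dimension six. Amer. J. Math. 111 (1989), 717--752.

\bibitem{CSW} S.~E.~Cappell, J.~L.~Shaneson, S.~Weinberger, Classes topologiques caract\'eristiques pour les actions de groupes sur les espaces singuliers. C. R. Acad. Sci. Paris S\'er. I 313 (1991), 293--295.

\bibitem{DR} G.~de Rham, Reidemeister's torsion invariant and rotations of $S^n$. In: Differential Analysis (Bombay, 1964), Oxford Univ. Press, 27--36.

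\bibitem{FPS} T.~Ferraiol, M.~Patr\~ao, L.~Seco, Jordan decomposition and dynamics on flag manifolds. Discrete Contin. Dyn. Syst. 26 (2010), 923--947.

\bibitem{Gro} M.~Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures. In: Functional Analysis on the Eve of the 21st Century, Vol.~II, Birkh\"auser, 1996, 1--213.

\bibitem{HP} I.~Hambleton, E.~K.~Pedersen, Topological equivalence of linear representations for cyclic groups: I. Ann. of Math. 161 (2005), 61--104. Parts I and II: arXiv:math/0109036.

\bibitem{HsP} W.-C.~Hsiang, W.~Pardon, When are topologically equivalent orthogonal transformations linearly equivalent? Invent. Math. 68 (1982), 275--316.

\bibitem{Ku} N.~H.~Kuiper, Topological conjugacy of real projective transformations. Topology 15 (1976), 13--22.

\bibitem{KR} N.~H.~Kuiper, J.~W.~Robbin, Topological classification of linear endomorphisms. Invent. Math. 19 (1973), 83--106.

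\bibitem{Lus} G.~Lusztig, Novikov's higher signature and families of elliptic operators. J. Differential Geom. 7 (1972), 229--256.

\bibitem{MR} I.~Madsen, M.~Rothenberg, On the classification of $G$-spheres. I. Equivariant transversality. Acta Math. 160 (1988), 65--104.

\bibitem{Mey} W.~Meyer, Die Signatur von lokalen Koeffizientensystemen und Faserb\"undeln. Bonner Math. Schriften 53 (1972).

\bibitem{Nov} S.~P.~Novikov, On manifolds with free abelian fundamental group and their application. Izv. Akad. Nauk SSSR Ser. Mat. 30 (1966), 207--246.

\bibitem{RS} T.~Rybalkina, V.~V.~Sergeichuk, Topological classification of M\"obius transformations. arXiv:1308.4224.

\end{thebibliography}

\end{document}
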